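\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\LV{{\mathscr L}}
\def\Ric{{\mathrm{Ric}}}
\def\dv{\mathop{\mathrm{div}}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf\Large Riesz transform on one-forms under a lower Ricci bound and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{11.5cm}\small
\noindent{\bf Abstract}. Let $M$ be a complete Riemannian manifold on which the Ricci curvature and the volumes of unit balls are bounded below, and let $\LV$ be the Hodge Laplacian. We prove that, for a dimensional constant $\lambda$, the Riesz transform $d(\lambda+\LV)^{-1/2}$ from one-forms to two-forms is bounded on $L^p$ for all $2\le p<\infty$. Nothing is assumed about the rest of the curvature tensor. Without the volume bound the result fails for every $p>2$, even on a Ricci-flat four-manifold. Along the way we prove a Poincar\'e inequality for one-forms. On a closed manifold it bounds the first positive eigenvalue on one-forms from below in terms of dimension, diameter, volume and a lower Ricci bound. On K\"ahler manifolds we obtain Calder\'on--Zygmund estimates for the complex Hessian.
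\end{minipage}
\end{center}

\tableofcontents

\section{Main results}

This paper is about the Riesz transform of the Hodge Laplacian $\LV=dd^*+d^*d$ on one-forms. All manifolds are connected, complete, without boundary, and of dimension $n\ge2$. For $v>0$ we write $M\in\mathcal M(n,v)$ if
$$\Ric\ge-(n-1)\quad\text{and}\quad |B(x,1)|\ge v,\ \ \forall\,x\in M.$$
On functions, $\Delta=\dv\nabla=-\LV$.

Strichartz \cite{st83} raised the problem of $L^p$ bounds for Riesz transforms and Hodge projections on complete manifolds. On functions, Bakry \cite{ba87} proved that
\begin{equation}\label{bakry}
\|d(\lambda-\Delta)^{-1/2}u\|_p\le C(p)\|u\|_p,\qquad 1<p<\infty,
\end{equation}
whenever $\lambda\ge0$ and $\Ric\ge-\lambda$. For $p<2$, Chen, Jiang, Li and Li \cite{cjll} recently showed that the scalar Riesz transform is bounded on every complete manifold.

On one-forms there are two transforms. The one given by $d^*$ is the adjoint of the operator in \eqref{bakry}. For the other, $d(\lambda+\LV)^{-1/2}$, Bakry's method needs a second hypothesis, namely a lower bound for the Weitzenb\"ock curvature on two-forms; see also \cite{li10}. When $n\ge4$, this curvature involves the Weyl tensor.

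For $p<2$ the second hypothesis can be avoided, because the Ricci curvature controls the heat semigroup on one-forms. For instance, if $\Ric\ge0$, then $d\LV^{-1/2}$ is bounded for $1<p\le2$ by Sikora \cite{si04}; see also \cite{ma16}. For $p>2$, the results we know of all restrict the curvature beyond its Ricci part. They treat asymptotically conic manifolds \cite{gs15}, or assume bounds on the curvature tensor and its derivative \cite{bdg23,ctw}. To our knowledge, it has been open whether the Ricci curvature suffices for $p>2$. We show that it does if the manifold is not collapsed, and that it does not in general.

\begin{theorem}[Non-collapsed case]\label{main}
Let $2\le p<\infty$. There exists $C=C(n,v,p)$ such that the following hold for all one-forms $\omega\in C_c^\infty$.

(i) If $M\in\mathcal M(n,v)$ and $\lambda=(36n)^2$, then
$$\|d(\lambda+\LV)^{-1/2}\omega\|_{p}\le C\|\omega\|_{p}.$$

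(ii) If $\Ric\ge0$ and $|B(x,r)|\ge vr^n$ for all $x$ and $r$, then
$$\|d\LV^{-1/2}\omega\|_{p}\le C\|\omega\|_{p}.$$
\end{theorem}

\begin{theorem}[Collapsed case]\label{collapsed}
For each $n\ge4$ there is a complete Ricci-flat $n$-manifold on which $d(\lambda+\LV)^{-1/2}$, acting on one-forms, is unbounded on $L^p$ for every $p>2$ and every $\lambda\ge0$.
\end{theorem}

The proof of Theorem \ref{main} starts from an idea that Jiang and Lin \cite{jl} used for Dirichlet operators on exterior domains. There, constants cannot be subtracted from a solution on a large ball that meets the obstacle. So the usual reverse H\"older inequality for the gradient is lost on such balls. Jiang and Lin estimate these balls by a global norm times a power weight, and carry this bound through the real variable argument as an error term. It does no harm, because the level sets of the weight are small.

For us, the obstacle is the region where $M$ does not look Euclidean. Let $\rho(x)$ be the scale below which $M$ is almost Euclidean near $x$, and suppose that $d^*d\alpha=0$. On balls below this scale, we show that $d\alpha$ is close in $L^2$ to a bounded form. On all other balls we settle for an error term, equal to a global norm of $\alpha$ times $\rho^{-\gamma}$. A Bochner argument on almost conical balls shows that $\gamma>0$ can be taken as small as we like. This is why every finite $p$ is reached, whereas $p<n$ is needed on exterior domains.

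In this argument exact forms take the place of constants. We therefore need the following inequality.

\begin{theorem}[Poincar\'e inequality]\label{poincare}
There exist $C,\Lambda>1$, depending only on $n$ and $v$, such that for $M\in\mathcal M(n,v)$, $x\in M$, $0<r\le1/\Lambda$ and every smooth one-form $\alpha$,
$$\inf_{u\in C^\infty(B(x,r))}\|\alpha-du\|_{L^2(B(x,r))}\le Cr\|d\alpha\|_{L^2(B(x,\Lambda r))}.$$
\end{theorem}

We give two applications. The first concerns the spectrum of $\LV$.

\begin{theorem}\label{gap}
Let $M$ be a closed $n$-manifold with $\Ric\ge-(n-1)$, $\mathrm{diam}\,M\le d_0$ and $|M|\ge v$. Then every positive eigenvalue of $\LV$ on one-forms is at least $c(n,v,d_0)>0$.
\end{theorem}

Such a bound was proved by Colbois and Courtois \cite{cc90} under two-sided bounds on the sectional curvature; see also \cite{man08}. Honda and Mondino \cite{hm1} proved it for $n=4$ under a two-sided Ricci bound. Theorem \ref{gap} answers the question, raised in \cite{hm1,hm2}, of whether a lower Ricci bound is enough in every dimension.

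The second application concerns the Poisson equation.

\begin{theorem}\label{kahler}
Let $M\in\mathcal M(n,v)$ be K\"ahler and $2\le p<\infty$. Then for all $u\in C_c^\infty(M)$,
\begin{equation}\label{cz}
\|\partial\bar\partial u\|_p\le C(n,v,p)\big(\|\Delta u\|_p+\|u\|_p\big).
\end{equation}
Under the hypotheses of Theorem \ref{main} (ii), the term $\|u\|_p$ can be dropped.
\end{theorem}

For $1<p\le2$, a lower Ricci bound controls the whole Hessian \cite{cct}. For large $p$ it does not. De Philippis and N\'u\~nez-Zimbr\'on \cite{dn23} showed that, for $p>n$, there is no uniform estimate of $\|\nabla^2u\|_p$ even for non-collapsed manifolds of non-negative sectional curvature. So $\partial\bar\partial$ cannot be replaced by $\nabla^2$ in \eqref{cz}, and $d$ cannot be replaced by $\nabla$ in Theorem \ref{main}.

Section 2 contains the estimates on almost conical balls and the proofs of Theorems \ref{poincare} and \ref{gap}. Theorem \ref{main} is proved in Section 3, and Theorems \ref{kahler} and \ref{collapsed} in Section 4.

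In Sections 2 and 3 we assume $M\in\mathcal M(n,v)$. Constants $C,c$ depend on $n$, $v$ and the exponents, and any further dependence is indicated. Forms are real, and one-forms are identified with vector fields. We put $\av F{p,B}=(\fint_B|F|^p)^{1/p}$. The parameter $\eta>0$ is always small in terms of $n$ and $v$. The letter $\Psi$ stands for a quantity that tends to $0$ with $\eta$, uniformly over $\mathcal M(n,v)$.

\section{Poincar\'e inequality for one-forms}

We measure the distance from a smooth one-form $\alpha$ to the exact forms by
$$e(\alpha;x,r)=\inf_{u\in C^\infty(B(x,r))}\|\alpha-du\|_{L^2(B(x,r))},\qquad E(\alpha;x,r)=r^{-1-n/2}e(\alpha;x,r).$$
We omit $\alpha$ when it is clear, and we also use
$$N_\eta(x,r)=E(x,r)+\eta^{-1}r\|d^*d\alpha\|_{L^\infty(B(x,r))}.$$
When the metric is rescaled, $E$ and $N_\eta$ scale in the same way as $|d\alpha|$.

\subsection{Some basic tools}

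By the Bishop--Gromov theorem, $|B(x,r)|\sim r^n$ for $r\le100$. The following facts are standard. In them $B$ has radius $r\le10$, the ratio $a\in(1,2]$ is fixed, and constants may depend on $a$.

\begin{itemize}
\item[(T1)] $\|u-u_B\|_{L^2(B)}\le Cr\|\nabla u\|_{L^2(B)}$. If $r$ is small and $u\in W^{1,2}_0(B)$, the mean $u_B$ can be omitted \cite{sc02}.
\item[(T2)] If $u\ge0$ and $\Delta u\ge-Kr^{-2}u$ weakly on $aB$, then $\sup_Bu\le C_K\fint_{aB}u$ \cite{sc02}.
\item[(T3)] $r\sup_B|\nabla u|\le C\sup_{aB}(|u|+r^2|\Delta u|)$ \cite{cy75,ji14}.
\item[(T4)] There is $\phi\in C_c^\infty(aB)$ with $0\le\phi\le1$, $\phi=1$ on $B$ and $r|\nabla\phi|+r^2|\Delta\phi|\le C$ \cite{cc96}.
\end{itemize}

We need three identities for a one-form $\beta$. The Weitzenb\"ock formula $\LV=\nabla^*\nabla+\Ric$ gives
\begin{equation}\label{b1}
\tfrac12\Delta|\beta|^2=|\nabla\beta|^2+\Ric(\beta,\beta)-\langle\LV\beta,\beta\rangle .
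\end{equation}
If $\Delta f$ is constant, then
\begin{equation}\label{b2}
\Delta\langle\beta,df\rangle=2\dv(\nabla^2f\,\beta)-\langle\LV\beta,df\rangle,
\end{equation}
since both sides equal $2\Ric(\beta,df)+2\langle\nabla\beta,\nabla^2f\rangle-\langle\LV\beta,df\rangle$. Finally, let $Q=\sum_{i,j}\nabla_i\beta_j\nabla_j\beta_i=|\nabla\beta|^2-|d\beta|^2$. If $d^*\beta=0$, commuting two derivatives gives
\begin{equation}\label{b3}
\dv\dv(\beta\otimes\beta)=Q+\Ric(\beta,\beta).
\end{equation}
Note that $-Q\le\min\{|\nabla\beta|^2,|d\beta|^2\}$.

Next we define smoothing operators. The operator $D=d+d^*$ is essentially self-adjoint, $D^2=\LV$, and $e^{itD}$ propagates at unit speed. So if $\varphi$ is bounded and its Fourier transform is supported in $[-r,r]$, then $\varphi(D)$ moves supports by at most $r$; cf.\ \cite{cgt82}. Fix an even real function $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$ and $\int t^k\chi(t)\,dt=0$ for $1\le k\le n$. Set
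$$\Phi(s)=\int\chi(t)e^{its}\,dt,\qquad S_r=\Phi(rD).$$
Since $\Phi$ is even, $S_r$ is a function of $\LV$. It preserves degrees and commutes with $d$ and $d^*$.

\begin{lem}\label{smooth}
Let $0<r\le1$ and $s>0$. For two-forms $F\in L^2$ and one-forms $\alpha\in C_c^\infty$,
\begin{align}
\|S_rF\|_{L^2(B(x,s))}+r^{1+n/2}\|d^*S_rF\|_{L^\infty(B(x,s))}&\le C\|F\|_{L^2(B(x,s+r))},\label{s1}\\
e(\alpha-S_r\alpha;x,s)&\le Cr\|d\alpha\|_{L^2(B(x,s+r))}.\label{s2}
\end{align}
\end{lem}

\begin{proof}
On one-forms, $|e^{-t\LV}\omega|\le e^{(n-1)t}e^{t\Delta}|\omega|$. The scalar heat kernel bound then gives $\|e^{-t\LV}\|_{2\to\infty}\le Ct^{-n/4}$ for $t\le1$. For $t\ge1$ this norm is at most $C$, because the semigroup contracts $L^2$. Hence $\|(1+r^2\LV)^{-n}\|_{2\to\infty}\le Cr^{-n/2}$ on one-forms. By the spectral theorem,
$$\|d^*S_rF\|_\infty\le Cr^{-n/2}\|(1+r^2D^2)^nD\Phi(rD)F\|_2\le Cr^{-1-n/2}\|F\|_2$$
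and $\|S_rF\|_2\le C\|F\|_2$. Finite propagation localizes these bounds to \eqref{s1}.

Write $1-\Phi(s)=s^2\Phi_1(s)$. Then $\Phi_1$ is even and of exponential type at most one, and $s\Phi_1(s)$ is bounded on $\rr$. We have
$$\alpha-S_r\alpha=r^2d^*\Phi_1(rD)d\alpha+d\big(r^2d^*\Phi_1(rD)\alpha\big).$$
The last term is exact. The operator $r^2d^*\Phi_1(rD)$ has $L^2$ norm at most $Cr$ and moves supports by at most $r$. This gives \eqref{s2}.
\end{proof}

\subsection{Estimates on almost conical balls}

Let $\Theta(x,r)$ be $|B(x,r)|$ divided by the volume of an $r$-ball in hyperbolic $n$-space. It is non-increasing in $r$, and $c\le\Theta\le1$ for $r\le2$. We call $B(x,r)$ {\em $\eta$-conical} if
$$r\le\eta\quad\text{and}\quad\Theta(x,r)\le(1+\eta)\Theta(x,2r).$$
Telescoping shows that there is $m_\eta<\infty$ such that, for all $x$ and $R\le1$,
\begin{equation}\label{count}
\#\{j\ge0:\ B(x,2^{-j}R)\text{ is not $\eta$-conical}\}\le m_\eta .
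\end{equation}

When studying a ball $B(x,r)$ with $r\le\eta$, we rescale so that $r=10$ and write $B_s=B(x,s)$. Then $\Ric\ge-\Psi$. The next lemma is due to Cheeger and Colding \cite{cc96}. We include a proof of the version we use.

\begin{lem}\label{conefn}
On a rescaled $\eta$-conical ball there is $f\in C^\infty(B_{10})$ with $\Delta f=n$ such that $|\nabla f|\le C$ and $|f-\frac12d(x,\cdot)^2|\le\Psi$ on $B_8$, and
$$\int_{B_8}\Big(|\nabla^2f-g|^2+\big||\nabla f|^2-2f\big|\Big)\le\Psi .$$
\end{lem}

\begin{proof}
Put $d_x=d(x,\cdot)$ and $f_0=d_x^2/2$. By Laplacian comparison, $\mu=n+\Psi-\Delta f_0$ is a non-negative measure on $B_{20}$. Fix a smooth $\zeta\ge0$ with $\zeta=1$ on $[0,10]$ and $\zeta=0$ on $[19,\infty)$, and set $z(s)=n\zeta(s)+s\zeta'(s)$. Then
$$\mu(B_{10})\le\int\zeta(d_x)\,d\mu\le\int z(d_x)+\Psi=-\int_{10}^{20}z'(s)|B_s|\,ds+\Psi .$$
On $[10,20]$, $|B_s|$ is within $\Psi$ of a constant multiple of $s^n$. Also $-\int z's^n\,ds=n\int(s^n\zeta)'\,ds=0$. Hence $\mu(B_{10})\le\Psi$.

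Solve $\Delta f=n$ with $f-f_0\in W_0^{1,2}(B_{10})$. Then $u=50-f$ is non-negative and lies in $W^{1,2}_0(B_{10})$, and its extension by zero satisfies $\Delta u\ge-n$. By (T1) we have $\|u\|_2\le C$, and (T2) applied to $u+1$ gives $|f|\le C$. Testing $\Delta(f-f_0)=\mu-\Psi$ against $f-f_0$ and using (T1), we get $\|f-f_0\|_{W^{1,2}(B_{10})}\le\Psi$.

By (T3), $|\nabla f|\le C$ on $B_9$, so $|f-f_0|\le\Psi$ on $B_8$. Since $|\nabla f_0|^2=2f_0$, we also have $\int_{B_9}||\nabla f|^2-2f|\le\Psi$. The Hessian bound follows by integrating
$$\tfrac12\Delta(|\nabla f|^2-2f)=|\nabla^2f-g|^2+\Ric(\nabla f,\nabla f)$$
against a cut-off from (T4) that is supported in $B_9$ and equals one on $B_8$.
\end{proof}

We come to the main geometric estimate. On a Ricci-flat cone, co-closed harmonic one-forms of sublinear growth are exact. This goes back to Cheeger and Tian \cite{ct94}. Chiu \cite{ch24} extended it to Ricci-flat manifolds of maximal volume growth, by means of a local $L^2$ estimate for the exterior derivative. Part (ii) below is a quantitative statement of the same kind, which needs only a lower Ricci bound.

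\begin{prop}\label{cone}
There is $C_0=C_0(n,v)\ge1$ such that the following hold for every $\eta$-conical ball $B=B(x,r)$ and every smooth one-form $\alpha$.

(i) $E(x,r/10)\le C_0\av{d\alpha}{2,B}+\Psi N_\eta(x,r)$.

(ii) If $0<\theta\le1/10$ and $\eta\le\eta(n,v,\theta)$, then $E(x,\theta r)\le C_0N_\eta(x,r)$.
\end{prop}

\begin{proof}
Rescale so that $r=10$, and put $J=d^*d\alpha$. After subtracting an exact form and multiplying by a constant, we may assume that
\begin{equation}\label{normal}
\|\alpha\|_{L^2(B_{10})}\le1,\qquad |J|\le\eta\ \text{ on }B_{10},
\end{equation}
and prove the estimates with $1$ in place of $N_\eta$. Take $f$ from Lemma \ref{conefn}, and put $H=\nabla^2f-g$.

{\em Step 1: choice of gauge.} Pick a regular value $t_0\in(18,19)$ of $f$. Let $U$ be the component of $\{y\in B_8:f(y)<t_0\}$ containing $x$. It is a smooth domain with $B_5\subset U\subset B_7$. Solve the Neumann problem
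$$\Delta u=\dv\alpha\ \text{ in }U,\qquad \partial_\nu u=\alpha(\nu)\ \text{ on }\partial U,$$
and set $\beta=\alpha-du$. This form is smooth on $\overline U$ and orthogonal to $du$. Thus
$$d^*\beta=0,\qquad \LV\beta=J,\qquad \beta(\nu)=0,\qquad \|\beta\|_{L^2(U)}\le1.$$
By \eqref{b1} and (T2), applied to $|\beta|^2+\eta^2$, we have $|\beta|\le C$ on $B_4$.

{\em Step 2: the radial component is small.} Let $\sigma=\langle\beta,df\rangle$. It vanishes on $\partial U$, where $\nabla f$ is normal. By \eqref{b2} and $\dv\beta=0$,
$$\Delta\sigma=2\dv(H\beta)-\langle J,df\rangle .$$
Take $h\in C_c^\infty(B_4)$ with $|h|\le1$, and solve $\Delta\psi=h$ in $U$ with $\psi=0$ on $\partial U$. The maximum principle gives $|\psi|\le(t_0-f)/n$. Hence $|\psi|\le C$ in $U$ and $|\nabla\psi|\le C$ on $\partial U$. By (T3), $|\nabla\psi|\le C$ on $\overline{B_4}$. In $U\setminus\overline{B_4}$ the function $\psi$ is harmonic, so $|\nabla\psi|^2+\psi^2$ is subharmonic there by \eqref{b1}. Therefore $|\nabla\psi|\le C$ on all of $U$, and
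$$\int\sigma h=\int_U\psi\,\Delta\sigma=-2\int_U\langle H\beta,\nabla\psi\rangle-\int_U\psi\langle J,df\rangle\le C\|H\|_{L^2(B_8)}+C\eta .$$
This shows that $\|\sigma\|_{L^1(B_4)}\le\Psi$. As $\sigma$ is bounded on $B_4$, also $\|\sigma\|_{L^2(B_4)}\le\Psi$.

{\em Step 3: a weighted inequality.} Let $W\ge0$ be a smooth non-increasing function on $\rr$ that vanishes on $[4,\infty)$. On $B_4$ put $w=W(f)$, which has compact support in $B_3$. From here on, $\Psi$ may depend on $W$. We have
$$\nabla^2w(\beta,\beta)=W'(f)|\beta|^2+W'(f)H(\beta,\beta)+W''(f)\sigma^2 ,$$
and the last two terms have $L^1$ norm at most $\Psi$. Integrate \eqref{b3} against $w$ and use $\Ric\ge-\Psi$. This gives
\begin{equation}\label{weighted}
-\int W'(f)|\beta|^2\le-\int Qw+\Psi\le\int\min\{|\nabla\beta|^2,|d\alpha|^2\}\,w+\Psi .
\end{equation}
A fixed $W$ with $W'\le-1$ on $[-1,1]$ yields $\int_{B_1}|\beta|^2\le C\int_{B_3}|d\alpha|^2+\Psi$. This is (i).

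{\em Step 4: proof of (ii).} By \eqref{b1} and Lemma \ref{conefn},
$$\int|\nabla\beta|^2w\le\frac12\int|\beta|^2\Delta w+\Psi\le\frac12\int|\beta|^2\big(nW'(f)+2fW''(f)\big)+\Psi .$$
Together with \eqref{weighted}, this shows that
\begin{equation}\label{mono}
\int|\beta|^2P(f)\ge-\Psi,\qquad\text{where } P(t)=2tW''(t)+(n+2)W'(t).
\end{equation}
Let $s=10\theta$ and $k=(n+2)/2$. Fix a smooth $\zeta\ge0$ that equals $1$ on $(-\infty,1]$ and $0$ on $[4,\infty)$. Choose $W$ with
$$W'(t)=-(t+s^2)^{-k}\zeta(t)\qquad\text{for }t\ge-s^2/2 .$$
For $-s^2/2\le t\le1$ we find $P(t)=-2ks^2(t+s^2)^{-k-1}<0$. For $t\ge1$ we have $|P(t)|\le C$, with $C$ independent of $s$.

If $\eta$ is small in terms of $\theta$, then $f\ge-s^2/2$ on $B_4$ and $f\le s^2$ on $B_s$. So $P(f)\le-cs^{-n-2}$ on $B_s$. We may also assume $\Psi\le1$ in \eqref{mono}. It follows that $s^{-n-2}\int_{B_s}|\beta|^2\le C$, with $C$ independent of $\theta$.
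\end{proof}

\begin{corollary}\label{morrey}
Let $0<\gamma<1$ and $0<2r\le R\le1$. For every smooth one-form $\alpha$,
$$\av{d\alpha}{2,B(x,r)}\le C_\gamma\Big(\frac Rr\Big)^\gamma\Big(E(x,R)+R\|d^*d\alpha\|_{L^\infty(B(x,R))}\Big).$$
\end{corollary}

\begin{proof}
Choose $\theta\le1/16$, a power of $1/2$, with $2C_0\le\theta^{-\gamma}$. Then fix $\eta$ as in Proposition \ref{cone} (ii), and put $a_j=N_\eta(x,\theta^jR)$. If $B(x,\theta^jR)$ is $\eta$-conical, then $a_{j+1}\le(C_0+\theta)a_j\le\theta^{-\gamma}a_j$. For the other $j$, of which there are at most $m_\eta$, we have $a_{j+1}\le\theta^{-1-n/2}a_j$. Hence
$$N_\eta(x,2r)\le C_\gamma(R/r)^\gamma N_\eta(x,R).$$
Now let $\phi$ be a cut-off for $B(x,r)$ in $B(x,2r)$, and pair $d^*d\alpha$ with $\phi^2(\alpha-du)$. Integrating by parts and taking the infimum over $u$ gives the Caccioppoli inequality $\av{d\alpha}{2,B(x,r)}\le CN_\eta(x,2r)$.
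\end{proof}

\subsection{From small balls to large balls}

Proposition \ref{cone} (i) is a Poincar\'e inequality with a small remainder on a larger ball. Two lemmas allow us to remove the remainder. The first is a \v Cech argument, of a kind also used in \cite{man08}.

\begin{lem}\label{glue}
Let $0<s\le1$, let $A\subset M$ be open with $\mathrm{diam}\,A\le Ks$, and let $e_0>\sup_{y\in A}e(\alpha;y,8s)$. Then there is a smooth closed one-form $\omega$ on $A$ with $\|\alpha-\omega\|_{L^2(A)}\le C_Ke_0$.
\end{lem}

\begin{proof}
Let $\{x_i\}$ be a maximal $s$-separated subset of $A$. It has at most $C_K$ points. Put $U_i=B(x_i,2s)$, and take a smooth partition of unity $\{\varphi_i\}$ on $A$, subordinate to $\{U_i\}$, with $|\nabla\varphi_i|\le C/s$. Choose $u_i$ with $\|\alpha-du_i\|_{L^2(B(x_i,8s))}\le e_0$.

If $U_i\cap U_j\ne\emptyset$, then $B(x_i,3s)\subset B(x_j,7s)$. So (T1) provides constants $c_{ij}=-c_{ji}$ with
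$$\|u_i-u_j-c_{ij}\|_{L^2(B(x_i,3s)\cap B(x_j,3s))}\le Cse_0 .$$
If $z\in U_i\cap U_j\cap U_k$, the three corresponding estimates all hold on $B(z,s)$. Hence
$$|c_{ij}+c_{jk}+c_{ki}|\le Cs^{1-n/2}e_0 .$$
The linear map that sends an antisymmetric family $(c_{ij})$ to these triple sums is determined by the nerve of $\{U_i\}$. There are at most $C_K$ possible nerves. So its kernel contains a family $(c'_{ij})$ with $|c_{ij}-c'_{ij}|\le C_Ks^{1-n/2}e_0$.

On $U_i\cap A$ set $w_i=\sum_j\varphi_j(u_j+c'_{ij})$. On overlaps we have $w_i-w_k=c'_{ik}$. Thus the forms $dw_i$ define a closed form $\omega$ on $A$. Moreover $u_i-w_i=\sum_j\varphi_j(u_i-u_j-c'_{ij})$, so $\|du_i-\omega\|_{L^2(U_i\cap A)}\le C_Ke_0$. Summing over $i$ finishes the proof.
\end{proof}

The second lemma is a local form of an argument of Anderson \cite{an90}.

\begin{lem}\label{anderson}
There is $\Lambda_1=\Lambda_1(n,v)>1$ such that, for $\Lambda_1r\le1$, every closed one-form on $B(x,\Lambda_1r)$ is exact on $B(x,r)$.
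\end{lem}

\begin{proof}
Suppose that such a form has a non-zero period on a loop in $B(x,r)$. Cut the loop into short arcs and join their end points to $x$ by minimal geodesics. This produces a loop $\ell$ at $x$ with length at most $3r$ and non-zero period. It has infinite order in $\pi_1(B(x,\Lambda_1r))$.

Put $R=\Lambda_1r/2$, and let $\tilde x$ be a lift of $x$ to the universal cover of $B(x,\Lambda_1r)$. Geodesics from $\tilde x$ exist up to length $2R$, so Bishop's inequality gives $|B(\tilde x,R)|\le CR^n$. Remove the cut locus of $x$ from $B(x,R/2)$, and lift the rest along minimal geodesics. We obtain a set $Y\subset B(\tilde x,R/2)$ that projects injectively and has $|Y|\ge cR^n$. The sets $\ell^kY$, $0\le k\le R/(6r)$, are disjoint and lie in $B(\tilde x,R)$. Hence $\Lambda_1\le C$, which is false if $\Lambda_1$ is chosen large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare}]
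The statement is local, so we may assume $\alpha\in C_c^\infty$. Let $0<\epsilon<1$. Apply Proposition \ref{cone} (i) to $S_r\alpha$ and use Lemma \ref{smooth}. If $\eta=\eta(\epsilon)$ is small and $B(y,r)$ is $\eta$-conical, we get
$$e(y,r/16)\le\epsilon\,e(y,r)+C_\epsilon r\|d\alpha\|_{L^2(B(y,2r))}.$$
On any other ball, $e(y,r/16)\le e(y,r)$. By \eqref{count}, for all $y$, $r\le1$ and $k\ge m_\eta$,
\begin{equation}\label{down}
e(y,16^{-k}r)\le\epsilon^{k-m_\eta}e(y,r)+C_\epsilon r\|d\alpha\|_{L^2(B(y,2r))}.
\end{equation}

Fix $x$, set $\Lambda=4\Lambda_1$, and let $r\le1/\Lambda$. Write $e^*(R,r)=\sup_{d(x,y)\le R}e(y,r)$. Lemma \ref{glue}, with $A=B(y,\Lambda_1r)$ and $s=r/128$, and Lemma \ref{anderson} give
\begin{equation}\label{up}
e^*(R,r)\le C_1e^*(R+\Lambda_1r,r/16),
\end{equation}
where $C_1=C_1(n,v)\ge1$. Take $\epsilon=1/(2C_1)$, and then $k\ge m_\eta$ so large that $C_1^{k+1}\epsilon^{k-m_\eta}\le1/2$. Apply \eqref{up} $k+1$ times, and then \eqref{down} with $r/16$ in place of $r$. The result is
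$$e^*(R,r)\le\tfrac12e^*(R+2\Lambda_1r,r/16)+Cr\|d\alpha\|_{L^2(B(x,R+2\Lambda_1r+r))}.$$
Iterate this from $R=0$. All balls that occur lie in $B(x,\Lambda r)$, so for every $j$,
$$e(x,r)\le2^{-j}\|\alpha\|_2+Cr\|d\alpha\|_{L^2(B(x,\Lambda r))}.$$
Now let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
By the Bishop--Gromov theorem, $M\in\mathcal M(n,v')$ for some $v'=v'(n,v,d_0)$. By the Hodge decomposition, a positive eigenvalue has an exact or a co-exact eigenform. In the first case it is an eigenvalue of $-\Delta$, and the bound is due to Li and Yau \cite{ly80}.

Let $\alpha$ be a co-exact eigenform. Apply Lemma \ref{glue} with $A=M$ and $8s=1/\Lambda$. By Theorem \ref{poincare}, there is a closed form $\omega$ with $\|\alpha-\omega\|_2\le C\|d\alpha\|_2$, where $C=C(n,v,d_0)$. Since $\alpha\perp\omega$, we get $\|\alpha\|_2^2\le C^2\|d\alpha\|_2^2=C^2(\LV\alpha,\alpha)$.
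\end{proof}

\section{Riesz transform on one-forms}

We apply one real variable criterion twice. The first application gives a reverse H\"older inequality for $d\alpha$, and the second gives Theorem \ref{main}.

\subsection{A criterion with an error term}

In the next statement, $G$ plays the part of the error term in \cite[Theorem 3.1]{jl}. The small parameter $\epsilon_0$ comes from Caffarelli and Peral \cite{cp98}. Criteria of this type are known in several forms \cite{acdh,am07,sh05}. For completeness we give a proof, by the stopping radius method of \cite{acm07}.

\begin{prop}\label{criterion}
Let $2<q<p<\infty$ and $\tau,K_0\ge1$. There exist $\epsilon_0,C>0$, depending on these numbers and on $n,v$, with the following property. Let $B_0$ be a ball of radius $R\le1$, and let $F\in L^2(3B_0)$ and $G\in L^q(2B_0)$ be non-negative. Suppose that on each ball $B$ of radius at most $R/\tau$ with $\tau B\subset2B_0$, we have $F\le F_1+F_2$ for some $F_1,F_2\ge0$ satisfying
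$$\av{F_1}{p,B}\le K_0\av F{2,\tau B}+\inf_BG,\qquad \av{F_2}{2,B}\le\epsilon_0\av F{2,\tau B}+\inf_BG .$$
Then $\av F{q,B_0}\le C\big(\av F{2,3B_0}+\av G{q,2B_0}\big)$.
\end{prop}

\begin{proof}
Put $A=\av F{2,3B_0}$. Let $1\le a<b\le2$ and $t>t_0:=C(b-a)^{-n/2}A$. If $C$ is large, then $\av F{2,B(x,r)}<t$ for all $x\in aB_0$ and $(b-a)R/(5\tau)\le r\le R$.

For almost every $x\in aB_0$ with $F(x)>t$, there is a largest $r_x\le R$ with $\av F{2,B(x,r_x)}\ge t$, and then $r_x<(b-a)R/(5\tau)$. Among these balls choose a disjoint family $\{B_i\}$ such that the balls $5B_i$ cover all their centers. Then
$$5\tau B_i\subset bB_0,\qquad \av F{2,5B_i}\le t,\qquad \av F{2,5\tau B_i}\le t,\qquad t^2|B_i|\le2\int_{B_i\cap\{F>t/2\}}F^2 .$$

Let $K\ge1$ and $\epsilon_0\le1$. Where $F>Kt$, either $F\le2F_2$ or $Kt<F\le2F_1$. So if $\inf_{5B_i}G\le\epsilon_0t$, the hypothesis on $5B_i$ gives
$$\int_{5B_i\cap\{F>Kt\}}F^2\le C(\epsilon_0^2+K^{2-p})t^2|B_i| .$$
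Otherwise $B_i\subset\{G>\epsilon_0t\}$, and we only use $\int_{5B_i}F^2\le Ct^2|B_i|$. Summing over $i$,
$$\int_{aB_0\cap\{F>Kt\}}F^2\le C(\epsilon_0^2+K^{2-p})\int_{bB_0\cap\{F>t/2\}}F^2+Ct^2\big|2B_0\cap\{G>\epsilon_0t\}\big| .$$

For $L>0$ set $X(a)=\int_{aB_0}F^2\min\{F,L\}^{q-2}$, which is finite. Multiply the last inequality by $(q-2)K^{q-2}t^{q-3}$ and integrate over $t_0<t<L/K$. Estimating the range $t\le t_0$ trivially, we obtain
$$X(a)\le C(K^{q-2}\epsilon_0^2+K^{q-p})X(b)+C_{K,\epsilon_0}\Big((b-a)^{-n(q-2)/2}A^q|B_0|+\int_{2B_0}G^q\Big).$$
Choose $K$ large and then $\epsilon_0$ small, so that the coefficient of $X(b)$ is at most $1/2$. Iterate along $a_j=2-\xi^j$, where $\xi<1$ satisfies $\xi^{-n(q-2)/2}<2$. This gives $X(1)\le C(A^q|B_0|+\int_{2B_0}G^q)$. Finally let $L\to\infty$.
\end{proof}

\subsection{The reverse H\"older inequality}

We call $B=B(x,r)$ {\em $\eta$-Euclidean} if $r\le\eta$ and there are harmonic functions $b_1,\dots,b_n$ on $B$ such that $|\nabla b_i|\le c_n$ and
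$$\fint_B\Big(\sum_{i,j}|\langle db_i,db_j\rangle-\delta_{ij}|+r^2\sum_i|\nabla^2b_i|^2\Big)\le\eta .$$
Here $c_n$ is a large dimensional constant. Let $\rho_\eta(x)$ be the supremum of those $s$ for which all balls $B(y,r)$ with $d(x,y)\le s$ and $r\le s$ are $\eta$-Euclidean. It is a positive $1$-Lipschitz function. We use the following known fact.

\begin{theorem}[\cite{cc96,cn13,co97}]\label{strat}
For $0<t,R\le1$,
$$\big|\{x\in B(x_0,2R):\ \rho_\eta(x)<tR\}\big|\le C_\eta t^{1/2}R^n .$$
\end{theorem}

To read this off from the references, rescale so that $R=1$, and let $\eta'<1/2$ be small. The quantitative stratification theorem \cite[Theorem 1.3]{cn13} gives an exceptional set of measure at most $C_{\eta'}t^{1/2}$. For each $x$ outside it, some ball $B(x,s)$ with $t\le s\le1$ is $\eta's$-close to a Euclidean ball in the Gromov--Hausdorff sense. Choose first $c$ and then $\eta'$ small in terms of $\eta$. By volume convergence \cite{co97} and the Bishop--Gromov theorem, all balls $B(y,r)$ with $d(x,y),r\le\sqrt c\,s$ have almost Euclidean volume. By the almost rigidity and almost splitting results of \cite{cc96,co97}, those with $r\le cs$ are $\eta$-Euclidean. Hence $\rho_\eta(x)\ge ct$.

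\begin{lem}\label{euclid}
There is $C_2=C_2(n,v)$ such that, for every $\eta$-Euclidean ball $B(x,r)$ and every smooth one-form $\alpha$,
$$\big\langle\big(|d\alpha|-C_2N_\eta(x,r)\big)_+\big\rangle_{2,B(x,r/10)}\le\Psi N_\eta(x,r).$$
\end{lem}

\begin{proof}
Rescale so that $r=10$, and normalize as in \eqref{normal}. Take a smooth domain $U$ with $B_7\subset U\subset B_8$. As in Step 1 of Proposition \ref{cone}, we find $\beta=\alpha-du$ on $U$ such that $\LV\beta=J$, and $|\beta|\le C$ on $B_6$.

Put $a_j=\langle\beta,db_j\rangle$. Let $h_j$ be harmonic on $B_6$ with $h_j-a_j\in W_0^{1,2}(B_6)$. By \eqref{b2},
$$\Delta(a_j-h_j)=2\dv(\nabla^2b_j\,\beta)-\langle J,db_j\rangle ,$$
and the energy estimate gives $\|a_j-h_j\|_{W^{1,2}(B_6)}\le\Psi$. The maximum principle and (T3) give $|h_j|+|\nabla h_j|\le C$ on $B_2$. Hence the tensor $Z=\sum_jdh_j\otimes db_j$ is bounded by $C$ on $B_2$.

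Let $\phi$ be a cut-off from (T4) for $B_1$ in $B_2$, and set $\Gamma=\sum_j\int\phi|dh_j|^2$. For a square matrix $P$, the matrices $P^TP-I$ and $PP^T-I$ have the same norm. Taking $P$ with rows $db_j$, we see that $|\beta|^2-\sum_ja_j^2$ has $L^1(B_2)$ norm at most $\Psi$. So by \eqref{b1},
$$\int\phi|\nabla\beta|^2\le\frac12\int|\beta|^2\Delta\phi+\Psi\le\frac12\sum_j\int h_j^2\Delta\phi+\Psi=\Gamma+\Psi .$$
Furthermore,
$$\langle\nabla\beta,Z\rangle=\sum_j\big(\langle da_j,dh_j\rangle-\nabla^2b_j(\beta,\nabla h_j)\big),\qquad |Z|^2=\sum_{i,j}\langle dh_i,dh_j\rangle\langle db_i,db_j\rangle .$$
The integral of each of these against $\phi$ is within $\Psi$ of $\Gamma$. Therefore $\int\phi|\nabla\beta-Z|^2\le\Psi$. The lemma follows, since $|d\alpha|=|d\beta|\le\sqrt2|\nabla\beta|$.
\end{proof}

\begin{prop}\label{rh}
Let $2<q<\infty$, and let $B_0=B(x_0,R)$ with $R\le1/6$. For every smooth one-form $\alpha$,
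$$\av{d\alpha}{q,B_0}\le C\Big(E(x_0,6R)+R\|d^*d\alpha\|_{L^\infty(6B_0)}\Big).\leqno(RH_q)$$
\end{prop}

\begin{proof}
Denote the expression in parentheses by $N_0$. We apply Proposition \ref{criterion} with $p=2q$, $\tau=10\Lambda$, $F=|d\alpha|$ and
$$G(x)=C_3N_0\Big(\frac R{\min\{\rho_\eta(x),R\}}\Big)^\gamma,\qquad\gamma=\frac1{4q}.$$
The constants $\eta$ and $C_3$ are chosen below, in this order. Let $B=B(x,r)$ satisfy $\tau r\le R$ and $\tau B\subset2B_0$.

Suppose first that $10B$ is $\eta$-Euclidean. By Theorem \ref{poincare},
$$N:=N_\eta(x,10r)\le C\av F{2,\tau B}+\eta^{-1}N_0 .$$
Take $F_1=C_2N$ and $F_2=(F-C_2N)_+$. Set $K_0=CC_2$, which does not depend on $\eta$ and determines $\epsilon_0$. Fix $\eta$ so that $C\Psi\le\epsilon_0$, with $\Psi$ from Lemma \ref{euclid}. Since $G\ge C_3N_0$, both hypotheses of the criterion hold on $B$ when $C_3$ is large.

Suppose next that $10B$ is not $\eta$-Euclidean. Then $\rho_\eta\le10r$ on $B$. By Corollary \ref{morrey},
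$$\av F{2,B}\le C(R/r)^\gamma N_0\le\inf_BG$$
when $C_3$ is large. On such a ball we take $F_1=0$ and $F_2=F$.

Since $\gamma q<1/2$, Theorem \ref{strat} gives $\av G{q,2B_0}\le CN_0$. Corollary \ref{morrey} also gives $\av F{2,3B_0}\le CN_0$. The criterion now yields $(RH_q)$.
\end{proof}

\subsection{Boundedness of the Riesz transform}

The last step follows the scheme of \cite{acdh}, with $S_r$ in place of the heat semigroup.

\begin{proof}[Proof of Theorem \ref{main}]
(i) The $L^2$ bound follows from the spectral theorem. Let $2<q<\infty$ and $p=2q$; we prove the $L^q$ bound. Put $\alpha=(\lambda+\LV)^{-1/2}\omega$, which is smooth, and $F=|d\alpha|$. Define
$$G_0(y)^2=\sup_{s>0}\frac1{\min\{s,1\}^n}\int_{B(y,s)}e^{-2n\,d(y,z)}|\omega(z)|^2\,dz .$$
The part $s\le1$ is controlled by the local maximal function of $|\omega|^2$. The part $s>1$ is controlled by Schur's test, because $\int e^{-2n\,d(y,z)}dz\le C$ by Bishop's inequality. Hence
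\begin{equation}\label{G0}
\|G_0\|_q\le C\|\omega\|_q .
\end{equation}

Let $B_0$ be a ball of radius $1/3$, let $\tau=7\Lambda$, and let $B=B(x,r)$ with $\tau r\le1/3$. Set
$$F_1=|dS_r\alpha|=|S_rd\alpha|,\qquad F_2=|(1-S_r)d\alpha| .$$
Apply $(RH_p)$ and Theorem \ref{poincare} to $S_r\alpha$, and then use \eqref{s1}. This gives
\begin{equation}\label{F1}
\av{F_1}{p,B}\le C\Big(\av{S_rd\alpha}{2,6\Lambda B}+r\|d^*S_rd\alpha\|_{L^\infty(6B)}\Big)\le C\av F{2,\tau B}.
\end{equation}

To estimate $F_2$, let $\varphi(s)=s(\lambda+s^2)^{-1/2}$ and $\varphi_r(s)=(1-\Phi(rs))\varphi(s)$. Taking components of degree two, we see that $F\le|\varphi(D)\omega|$ and $F_2\le|\varphi_r(D)\omega|$. Write $\varphi(s)=\int\kappa(t)e^{its}dt$ in the sense of distributions. Away from $0$, $\kappa$ is a multiple of $\mathrm{sgn}(t)K_1(\sqrt\lambda|t|)$, where $K_1$ is the modified Bessel function. So
$$|\kappa^{(k)}(t)|\le C_k|t|^{-1-k}e^{-\sqrt\lambda|t|/2}.$$
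The kernel of $\varphi_r$ is $\kappa_r=\kappa-\kappa*(r^{-1}\chi(\cdot/r))$. By Taylor's formula and the vanishing moments of $\chi$,
\begin{equation}\label{kernel}
|\kappa_r(t)|\le Cr^n|t|^{-1-n}e^{-\sqrt\lambda|t|/4},\qquad|t|\ge2r .
\end{equation}

For $j\ge1$, let $\omega_j$ be the restriction of $\omega$ to $2^{j+3}B\setminus2^{j+2}B$. Its support is at distance at least $l=2^{j+1}r$ from $B$. Split $\kappa_r$ by a smooth cut-off that is supported in $|t|<l$ and equals one on $|t|\le l/2$. By finite propagation, the inner part contributes nothing on $B$. The outer part is estimated by its $L^1$ norm. As $\sqrt\lambda=36n$, we obtain
$$\|\varphi_r(D)\omega_j\|_{L^2(B)}\le C2^{-jn}e^{-9n2^jr}\|\omega_j\|_2\le C2^{-jn}(2^jr)^{n/2}\inf_BG_0 .$$
Here we used that $2^{j+3}B\subset B(y,9\cdot2^jr)$ for $y\in B$. For the restriction of $\omega$ to $8B$ we use $\|\varphi_r\|_\infty\le C$. Summing,
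\begin{equation}\label{F2}
\av{F_2}{2,B}\le C\inf_BG_0 .
\end{equation}
The kernel $\kappa$ itself satisfies \eqref{kernel} with $r=1$. So the same computation gives $\av F{2,3B_0}\le C\inf_{3B_0}G_0$.

By \eqref{F1} and \eqref{F2}, Proposition \ref{criterion} applies with $G=CG_0$, and
$$\int_{B_0}F^q\le C\int_{2B_0}G_0^q .$$
Sum this over a cover of $M$ by balls $B_0$ whose doubles have bounded overlap. With \eqref{G0}, this proves (i).

(ii) For every $\epsilon>0$, the manifold $(M,\epsilon^2g)$ belongs to $\mathcal M(n,v)$. Hence (i) gives
$$\|d(\epsilon^2\lambda+\LV)^{-1/2}\omega\|_p\le C\|\omega\|_p .$$
There are no non-zero $L^2$ harmonic one-forms, since $\Ric\ge0$ and $|M|=\infty$. By the spectral theorem, $d(\epsilon^2\lambda+\LV)^{-1/2}\omega\to d\LV^{-1/2}\omega$ in $L^2$ as $\epsilon\to0$. Fatou's lemma completes the proof.
\end{proof}

\section{Further results and remarks}

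We turn to K\"ahler manifolds, which supply both the application and the counterexample.

\begin{proof}[Proof of Theorem \ref{kahler}]
The complex structure $I$ acts on one-forms as a pointwise isometry that commutes with $\LV$. The form $dIdu$ is a constant multiple of $\partial\bar\partial u$. For $\lambda>0$,
\begin{equation}\label{factor}
dIdu=\big[d(\lambda+\LV)^{-1/2}\big]\,I\,\big[d(\lambda-\Delta)^{-1/2}\big](\lambda-\Delta)u .
\end{equation}
This also holds for $\lambda=0$ if $\Ric\ge0$ and $|M|=\infty$. Both claims now follow from Theorem \ref{main} and \eqref{bakry}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collapsed}]
It is enough to treat $n=4$. For larger $n$, take the product with a flat torus and use forms pulled back from the first factor.

We use the Gibbons--Hawking construction with infinitely many poles, as in \cite{akl89}. Let $\Sigma\subset\rr^3$ be discrete and such that
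$$V(x)=1+\sum_{a\in\Sigma}\frac1{2|x-a|}$$
converges off $\Sigma$. The construction gives a smooth Ricci-flat K\"ahler four-manifold $M$ and a smooth proper map $x:M\to\rr^3$. Over $\rr^3\setminus\Sigma$ this map is a circle bundle, with a connection form $\vartheta$ of period $2\pi$, and
$$g=V|dx|^2+V^{-1}\vartheta^2,\qquad d\vartheta=*dV,\qquad Idx_1=\pm V^{-1}\vartheta .$$
Since $V\ge1$ and $x$ is proper, $M$ is complete. For functions of $x$, the Laplacian is $V^{-1}\Delta_{\rr^3}$ and the volume element is $2\pi V\,dx$. Also,
$$|dIdx_1|_g=\big|V^{-1}{*dV}-V^{-2}dV\wedge\vartheta\big|_g=\sqrt2\,V^{-2}|\nabla V| ,$$
where the last gradient is Euclidean.

For $m\ge1$ put $z_m=10\cdot4^me_1$, and take
$$\Sigma=\{z_m+km^{-2}e_3:\ m\ge1,\ 1\le k\le m\}.$$
Near $z_m$ use the coordinate $y=m(x-z_m)$, and write $V=m^2W_m(y)$. Then
$$W_m(y)=\frac1{2m}\sum_{k=1}^m\frac1{|y-(k/m)e_3|}+O(m^{-2}),$$
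where the remainder is positive and is estimated in $C^1(\{|y|\le3\})$. On this ball, $W_m\ge1/8$ and $\int W_m\,dy\le C$. The volume element becomes $2\pi m^{-1}W_m\,dy$.

Fix $\zeta\in C_c^\infty(\{|y|<3\})$ with $\zeta=1$ for $|y|\le2$, and set $u_m=y_1\zeta(y)\in C_c^\infty(M)$. Both $u_m$ and $\Delta u_m=W_m^{-1}\Delta_y(y_1\zeta)$ are bounded uniformly in $m$. Hence
$$m\big(\|u_m\|_p^p+\|\Delta u_m\|_p^p\big)\le C .$$
For $|y|<2$ we have $|dIdu_m|_g=\sqrt2\,W_m^{-2}|\nabla_yW_m|$, and so
$$m\|dIdu_m\|_p^p\ge\int_{|y|<2}W_m^{1-2p}|\nabla_yW_m|^p\,dy .$$
Away from the segment $[0,e_3]$, the functions $W_m$ converge locally in $C^1$ to
$$W_\infty(y)=\frac12\int_0^1\frac{dt}{|y-te_3|}.$$
At a small distance $s$ from the middle third of the segment, $W_\infty\sim\log(1/s)$ and $|\nabla W_\infty|\sim1/s$. By Fatou's lemma, for every $p>2$,
$$\liminf_{m\to\infty}\,m\|dIdu_m\|_p^p\ge c\int_0^{c}s^{1-p}\Big(\log\frac1s\Big)^{1-2p}ds=\infty .$$
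Thus no inequality of the form \eqref{cz} holds on $M$ when $p>2$. But \eqref{bakry} holds on $M$ for every $\lambda\ge0$. By \eqref{factor}, $d(\lambda+\LV)^{-1/2}$ is unbounded on $L^p$.
\end{proof}

\begin{remark}
Since $|dIdu|\le C|\nabla^2u|$, the example also shows that the inequality $\|\nabla^2u\|_p\le C(\|\Delta u\|_p+\|u\|_p)$ can fail for all $p>2$ on a complete Ricci-flat manifold.
\end{remark}

\begin{remark}
Under the hypotheses of Theorem \ref{main} (ii), that theorem and \cite{si04} show that $T=d\LV^{-1/2}$ is bounded on $L^p$ for all $1<p<\infty$. The orthogonal projection onto the $L^2$ closure of the forms $d\omega$, with $\omega$ a one-form in $C_c^\infty$, equals $TT^*$. It is therefore bounded on $L^p$ for all $1<p<\infty$ as well. Our proof uses that the Weitzenb\"ock term on one-forms is the Ricci tensor, and we make no claim about $d\LV^{-1/2}$ in higher degrees.
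\end{remark}

\end{document}
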